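\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,microtype}
\usepackage[margin=1.3in]{geometry}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\BG}{\overline{B\Gamma}{}}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Av}{Av}

\title{Haefliger's space in finite regularity has\\ uncountable higher homotopy groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\vspace{-1cm}
\begin{abstract}
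We show that the classifying space for framed codimension $n$ foliations of class $C^r$, $1<r<\infty$, has uncountable rational homotopy in \emph{every} degree $n+m$ with $m\geq 2$ and $m>n/(r-1)$, unless $r$ is an integer equal to $1+n/2$. The proof uses tori of diffeomorphisms with disjoint supports. We detect these by \emph{a)} an obstruction coming from $\ell^m$-valued cocycles, and \emph{b)} a construction of such cocycles from random perturbations of a group action.
\end{abstract}

\section{Introduction}

The homotopy theory of foliations depends strongly on their regularity. Let $\BG^r_n$ be Haefliger's classifying space for codimension $n$ structures of class $C^r$ with trivialized normal bundle \cite{Haefliger}; non-integer values of $r$ refer to H\"older classes. Tsuboi proved that $\BG^1_n$ is contractible \cite{Ts89}. For $r\geq 2$, on the other hand, secondary characteristic classes detect uncountable homotopy groups in degree $2n+1$ and, when $n\geq 2$, in many higher degrees \cite{Th72, Hu85}. In codimension one, the Godbillon--Vey class extends to all $r>3/2$ \cite{HK}.

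Which homotopy groups of $\BG^r_n$ are nonzero when $r>1$? This is an old problem; see \cite{Hu09} and \cite[Section 9]{NY}. The space is $n$-connected, and it is $(n+1)$-connected for integers $r\neq n+1$ and for $r=\infty$ \cite{Haefliger, Ma74, Th74}. Tsuboi \cite{Ts85} showed that
\begin{equation}\label{tsuboi}
\pi_{n+m}(\BG^r_n)=0 \quad\text{ if }\quad 1\leq r<\lfloor (n+1)/m\rfloor-1 .
\end{equation}
In the other direction, secondary classes have been the only available tool (see \cite{Nariman}). They say nothing when $r$ is close to $1$, nothing in degrees at most $2n$, and nothing about $\pi_k(\BG^r_1)$ for $k>3$. Here we give a different method, which applies in all of these situations.

\begin{theorem}\label{main thm}
Let $n\geq 1$ and $1<r<\infty$. If $r$ is an integer, assume that $r\neq 1+n/2$. Then for every integer $m\geq 2$ such that
$$r>1+\frac{n}{m},$$
the vector space $\pi_{n+m}(\BG^r_n)\otimes\Q$ has dimension at least $2^{\aleph_0}$.
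\end{theorem}

\noindent Thus Tsuboi's bound \eqref{tsuboi} is optimal up to an additive constant independent of $n$ and $m$. His contractibility theorem is also optimal, in a strong sense.

\begin{corollary}\label{cor}
For every $n\geq 1$ and $0<\alpha<1$, all but finitely many homotopy groups of $\BG^{1+\alpha}_n$ are uncountable. In codimension one, $\pi_k(\BG^r_1)$ is uncountable for every $k\geq 3$ and every finite $r>3/2$.
\end{corollary}

We deduce Theorem \ref{main thm} from a statement about the discrete group $G=\Diff^r_c(\R^n)$. Let $G_-$ and $G_+$ be the subgroups of elements with compact support in the half spaces $\{x_1<0\}$ and $\{x_1>0\}$. They commute, so there is a product map
$$\bigoplus_{0<i<m}H_i(G_-;\Q)\otimes H_{m-i}(G_+;\Q)\to H_m(G;\Q).$$
We call its image $D_m$ the space of \emph{decomposable} classes.

\begin{theorem}\label{group thm}
For $n$, $r$ and $m$ as in Theorem \ref{main thm}, there are $2^{\aleph_0}$ homomorphisms $\Z^m\to G$ whose fundamental classes are linearly independent in $H_m(G;\Q)/D_m$. For each of them, the sets of points moved by the $m$ generators are pairwise disjoint.
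\end{theorem}

The idea of the proof is as follows. If too many of these tori were boundaries, the Baire category theorem would give an open set of them that bound chains of one combinatorial type, with one bound on $C^r$ norms. We perturb a torus in this set by many small bumps with random signs, and compute the correlation between a single sign and the logarithmic Jacobians of the diffeomorphisms in the bounding chain. In a limit, these correlations become cocycles with values in functions on an orbit. The inequality $m(r-1)>n$ places the values in $\ell^m$, so that $m$ such cocycles can be multiplied and summed over the orbit. The resulting cohomology class is nonzero on the torus, a contradiction.

Several ingredients have classical precedents. The use of metric entropy to obstruct identities among functions of finite smoothness goes back to Vitushkin \cite{Vitushkin} and Kolmogorov--Tikhomirov \cite{KT}. The logarithmic Jacobian underlies the Godbillon--Vey cocycle, and the passage from approximate to exact cocycles by rescaling is familiar from Thurston's stability theorem \cite{ThStab}.

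Haefliger and Thurston conjectured that $\BG^r_n$ is $2n$-connected \cite{Th74}. A bound of this order was announced in \cite{Meigniez}, but the conjecture is listed as open in \cite{NY}. Taking $m=n$ in Theorem \ref{main thm} shows that it fails whenever $n\geq2$, $r>2$ and the theorem applies. Our method gives nothing for $r=\infty$. We also do not treat integers $r=1+n/2$, or the gap between \eqref{tsuboi} and the range of Theorem \ref{main thm}.

\section{Tori and cocycles}

Throughout, $n$, $r$ and $m$ are as in Theorem \ref{main thm}, $\alpha=r-1$, and homology has rational coefficients. For $s>0$, write $s=q+\theta$ with $q\in\Z$ and $0<\theta\leq 1$. Let $\|v\|_{(s)}$ be the sum of the $C^q$ norm of $v$ and the $\theta$-H\"older seminorm of its derivatives of order $q$. For integer $s$, this is equivalent to the $W^{s,\infty}$ norm. We write $\|v\|_p$ for $L^p$ and $\ell^p$ norms.

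\subsection{A space of tori}

Commuting elements $t=(t_1,\dots,t_m)$ of a group determine a homology class $[t]$ of degree $m$, represented by the bar cycle $\sum_{\pi}\sgn(\pi)[t_{\pi(1)}|\cdots|t_{\pi(m)}]$.

Let $X_0$ be the set of tuples $f=(f_1,\dots,f_m)$ of smooth maps $\R^n\to\R^n$ that have compact support in $(0,1)^n$ and satisfy $\|Df_k\|_\infty<1/2$ and $|f_k||f_{k'}|\equiv 0$ for $k\neq k'$. Let $X$ be its completion in the norm $\|\cdot\|_{(r)}$. This is a perfect Polish space. For $f\in X$, the maps $\id+f_k$ lie in $G$ and move pairwise disjoint sets of points. They therefore commute, and define a class $z(f)\in H_m(G)$.

We first sort the possible linear relations among these classes into countably many types.

\begin{definition}
A \emph{pattern} consists of
\begin{itemize}
\item a finitely presented group $\Pi$, a finite symmetric generating set $S$, and an integer $L\geq 1$;
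\item commuting $m$-tuples $t^1,\dots,t^N$ in $S$, and rational numbers $c_1,\dots,c_N$ with $c_1\neq0$;
\item subsets $A,B\subset S$ such that every element of $A$ commutes with every element of $B$.
\end{itemize}
We require that $\sum c_\nu[t^\nu]$ lie in the image of $\bigoplus_{0<i<m}H_i(\langle A\rangle)\otimes H_{m-i}(\langle B\rangle)$ in $H_m(\Pi)$.

A \emph{bounded action} of the pattern is a homomorphism $\rho:\Pi\to\Diff^1(\R^n)$ with the following properties. For each $s\in S$, the map $\rho(s)$ is supported in $[-L,L]^n$ and $\|\rho(s)-\id\|_{(r)}\leq L$. Moreover, $\rho(A)$ is supported in $\{x_1\leq -1/L\}$ and $\rho(B)$ in $\{x_1\geq 1/L\}$.

The \emph{locus} of the pattern is the set of $(f^1,\dots,f^N)\in X^N$ for which some bounded action satisfies $\rho(t^\nu_k)=\id+f^\nu_k$ for all $\nu$ and $k$.
\end{definition}

\begin{lemma}\label{locus lem}
Up to isomorphism there are countably many patterns, and each has closed locus. If $\sum c_\nu z(f^\nu)\in D_m$ with $c_1\neq 0$, then $(f^1,\dots,f^N)$ lies in the locus of some pattern.
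\end{lemma}

\begin{proof}
Countability is clear. Since $r>1$, any sequence of bounded actions has a subsequence converging in $C^1$ on generators, and the limit is a bounded action. Hence loci are closed.

A relation $\sum c_\nu z(f^\nu)\in D_m$ is an equation among finite bar chains. This equation, the cycle conditions on the chains in $G_\pm$, and the required commutation relations all follow from finitely many relations among finitely many elements of $G$. Take these as a presentation of $\Pi$. Let $A$ and $B$ consist of the entries of the cycles in $G_-$ and $G_+$, and choose $L$ large.
\end{proof}

Our goal is the following statement.

\begin{proposition}\label{locus prop}
The locus of every pattern has empty interior.
\end{proposition}

\subsection{An obstruction}

Let $\Pi$ act on a set $\Omega$. By a \emph{cocycle} we mean a map $\beta:\Pi\to\ell^m(\Omega)$ such that
$$\beta(gh)(y)=\beta(g)(hy)+\beta(h)(y).$$
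Given a pattern, we abbreviate $t^1_k$ to $t_k$.

\begin{lemma}\label{obstruction lem}
For any pattern, there is no $\Pi$-set $\Omega$ carrying cocycles $\beta_1,\dots,\beta_m$ with all of the following properties.
\begin{enumerate}[(a)]
\item $\beta_k(t_{k'})=\delta_{kk'}\,b$, where $b$ is a function with $\sum_y b(y)^m\neq0$, and each $t_k$ fixes every point at which $b\neq 0$.
\item $\beta_k(t^\nu_{k'})=0$ for $\nu\geq2$.
\item There is a partition $\Omega=\Omega_-\sqcup\Omega_+$ such that each $s\in B$ fixes $\Omega_-$ pointwise and has $\beta_k(s)=0$ there, and the same holds for $A$ and $\Omega_+$.
\end{enumerate}
\end{lemma}

\begin{proof}
By H\"older's inequality, $(v_1,\dots,v_m)\mapsto\sum_y\prod_k v_k(y)$ is a well defined, invariant, multilinear form on $\ell^m(\Omega)$. Applying it to the cup product of the $\beta_k$ gives a real valued $m$-cocycle on $\Pi$, namely
$$\kappa(g_1,\dots,g_m)=\sum_{y\in\Omega}\ \prod_{k=1}^m\beta_k(g_k)(g_{k+1}\cdots g_m\,y).$$
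By (a), only the identity permutation contributes to $\kappa[t^1]$, and $\kappa[t^1]=\sum_y b(y)^m\neq0$. By (b), $\kappa[t^\nu]=0$ for $\nu\geq2$.

By (c), both parts of $\Omega$ are invariant under $\langle A\rangle\times\langle B\rangle$. On this product, the sum over $\Omega_-$ is a cocycle pulled back from $\langle A\rangle$, and the sum over $\Omega_+$ is pulled back from $\langle B\rangle$. Both vanish on a cross product of two classes of positive degree. The relation in the pattern now gives $c_1\kappa[t^1]=0$, a contradiction.
\end{proof}

\section{Random perturbations}\label{random sec}

In this section we suppose that the locus of some pattern has an interior point, and produce approximate cocycles. We may take this point $(f^1,\dots,f^N)$ in $X_0^N$. Choose a closed dyadic cube $Q\subset(0,1)^n$ disjoint from the supports of all the $f^1_k$. Fix a finite set of defining relators for $\Pi$, written as words in $S$ and including the words $s^{-1}s$.

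The construction has two integer parameters, $J$ and $w$, and we put $\lambda=2^w$. \emph{Constants $C$ do not depend on $J$ or $w$. The notation $o(\cdot)$ refers to $w\to\infty$ with $J$ fixed.} A dyadic cube of side $2^{-j}$ has \emph{generation} $j$. The $M=|Q|\lambda^n$ subcubes of $Q$ of generation $w$ are called \emph{coarse}, and from now on $j$ ranges over $w+1,\dots,w+J$.

Fix $r'$ with $\max(1,\alpha)<r'<r$, and put $\eta=\lambda^{-r'}$. By \cite{KT}, a $\|\cdot\|_{(r)}$-bounded set of maps supported in a fixed cube can be covered by $\exp(O(\eta^{-n/r}))$ sets of uniform diameter at most $\eta$. Our choice of $r'$ gives
\begin{equation}\label{eta}
\eta^{-n/r}=o(M),\qquad \eta=o(\lambda^{-1}),\qquad \eta^{\min(\alpha,1)}=o(\lambda^{-\alpha}).
\end{equation}
We also use the bounded differences inequality \cite{McDiarmid}. Suppose a function of $M$ independent variables changes by at most $1$ when one variable is changed. Then it exceeds its mean by $\tau$ or more with probability at most $\exp(-2\tau^2/M)$, and likewise from below.

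\subsection{The perturbations}

We will place bumps on a family $\cI=\bigcup_j\cI_j$ of dyadic cubes, where $\cI_j$ consists of cubes of generation $j$. There are three cases.
\begin{enumerate}[(I)]
\item $r$ is not an integer. Then $\cI_j$ consists of all subcubes of $Q$ of generation $j$.
\item $r$ is an integer and $\alpha>n/2$. Then $\cI_j$ is as in (I).
\item $r$ is an integer and $\alpha<n/2$. We assign one value of $j$ to each coarse cube, and $\cI_j$ consists of the generation $j$ subcubes of the coarse cubes with value $j$.
\end{enumerate}
The total volume $V=\sum_{I\in\cI}|I|$ is $J|Q|$ in the first two cases and $|Q|$ in the third. Give the set of pairs $(I,x)$, $x\in I\in\cI$, normalized Lebesgue measure, and write $\Av$ for the average over this set. When a cube $I$ is understood, $j$ denotes its generation.

Using many generations lets us find a scale at which any two points of an orbit are either very close or very far apart. Choose finite sets $\Pi_J$ increasing to $\Pi$ and numbers $R_J\geq 2$ tending to infinity, so slowly that $|\Pi_J|\log R_J/J\to0$. Call $(I,x)$ \emph{resonant} for a bounded action $\rho$ if
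$$2^j|\rho(g)x-x|\in[R_J^{-1},R_J]\quad\text{for some } g\in\Pi_J.$$

\begin{lemma}\label{resonance lem}
For large $w$, and a suitable assignment in case (III), the resonant pairs of every bounded action have measure at most $|\Pi_J|(2\log_2R_J+4)/J$.
\end{lemma}

\begin{proof}
In cases (I) and (II), just note that given $g$ and $x$, at most $2\log_2R_J+1$ generations are resonant.

In case (III), choose the assignment independently and uniformly at random. The maps $\rho(g)-\id$, for $g\in\Pi_J$ and $\rho$ bounded, form a $\|\cdot\|_{(r)}$-bounded set. By \eqref{eta}, they lie within distance $2^{-w-J}/(2R_J)$ of a set of $\exp(o(M))$ maps $d$. For each $d$, the measure of the pairs with $2^j|d(x)|\in[(2R_J)^{-1},2R_J]$ has expectation at most $(2\log_2R_J+3)/J$. It exceeds its expectation by $1/J$ with probability at most $\exp(-2M/J^2)$. So some assignment works for all $d$ at once.
\end{proof}

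Fix a smooth function $\varphi$ with compact support in $(0,1)^n$ such that $\psi=\partial_1\varphi$ equals $1$ on the \emph{middle third} $[1/3,2/3]^n$. Let $\varphi_I$ and $\psi_I$ be their compositions with the homothety taking $I$ to $[0,1]^n$.

Give each coarse cube a color in $\{1,\dots,m\}$, and each $I\in\cI$ a sign $\omega_I$, all independently and uniformly at random. We call the outcome $\xi$, and regard it as $M$ independent variables, one for each coarse cube. Write $\E$ for expectation over $\xi$. Put
$$F=\sum_{I\in\cI}a\,2^{-jr}\sigma_I\,\omega_I\,\varphi_I ,$$
and let $F_k=F_k^\xi$ agree with $F$ on the coarse cubes of color $k$ and vanish elsewhere.

The numbers $a$ and $\sigma_I$ depend on a small constant $\epsilon>0$. In cases (I) and (III), $a=\epsilon$ and $\sigma_I=1$. In case (II), $a=c_0\epsilon/\sqrt J$ for a small constant $c_0$, and $\sigma_I\in\{0,1\}$ is defined by induction on the generation: if $F_{<j}$ is the sum over earlier generations, then $\sigma_I=1$ exactly when $|D^rF_{<j}|\leq\epsilon$ at the center of $I$. Note that $\sigma_I$ depends only on the signs of cubes strictly containing $I$.

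\begin{lemma}\label{norm lem}
We have $\|F_k\|_{(r)}\leq C\epsilon$, with $C$ independent of $\epsilon$. If $c_0$ is small enough, then $p_I:=\E\sigma_I\geq1/2$ for all $I$.
\end{lemma}

\begin{proof}
In case (III) the bumps have disjoint supports and the bound is immediate. In case (I), write $r=q+\theta$ with $0<\theta<1$. Then
$$|D^qF_k(x)-D^qF_k(x')|\leq C\epsilon\sum_j\min\big(2^{-j\theta},\,2^{j(1-\theta)}|x-x'|\big)\leq C\epsilon|x-x'|^\theta .$$
In case (II), the oscillation of $D^rF_{<j}$ on a cube of generation $j$ is at most $Ca\sum_{j'<j}2^{j'-j}\leq Ca$. Considering the smallest cube $I\ni x$ with $\sigma_I=1$ shows that $|D^rF(x)|\leq\epsilon+Ca$. In all cases, derivatives of order less than $r$ are bounded by geometric series.

Finally, in case (II) the variables $\sigma_I\omega_I$ are orthogonal, so $\E|D^rF_{<j}(x)|^2\leq CJa^2=Cc_0^2\epsilon^2$. Chebyshev's inequality gives $p_I\geq1-Cc_0^2$.
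\end{proof}

Fix $\epsilon$ so small that replacing each $f^1_k$ by $f^1_k+F_k^\xi e_1$ always gives a point of the locus; here $e_1$ is the first basis vector of $\R^n$. For every $\xi$, choose a bounded action $\rho_\xi$ realizing this point. Nothing is assumed about the way $\rho_\xi$ depends on $\xi$.

\subsection{Linearization}

By \eqref{eta} and the pigeonhole principle, there is a set $\Xi$ of outcomes, of probability at least $\exp(-o(M))$, on which each $\rho_\xi(s)$, $s\in S$, varies by at most $\eta$ in the uniform norm. For each outcome $\xi$, choose $\xi^*\in\Xi$ differing from $\xi$ on as few coarse cubes as possible. If $\tau$ is the expected number of such cubes, the bounded differences inequality shows that $\Xi$ has probability at most $\exp(-2\tau^2/M)$. Therefore $\tau=o(M)$.

Fix $\xi_0\in\Xi$, put $\rho=\rho_{\xi_0}$, and define random functions
$$u_s=\log\det D\rho_{\xi^*}(s)-\log\det D\rho(s),\qquad s\in S.$$
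They are supported in $[-L,L]^n$ and satisfy $\|u_s\|_{(\alpha)}\leq C$. From now on we view these functions and actions on the torus $\T=\R^n/4L\Z^n$.

Let $s_q\cdots s_1$ be a relator. Apply the chain rule to this word for $\rho_{\xi^*}$ and for $\rho$, and subtract. The two actions are $C\eta$-close on its subwords, so \eqref{eta} gives
\begin{equation}\label{relator}
\sum_{i=1}^q u_{s_i}\circ\rho(s_{i-1}\cdots s_1)=O(\eta^{\min(\alpha,1)})=o(\lambda^{-\alpha}),
\end{equation}
uniformly on $\T$ and in $\xi$. Next, we have $u_{t_k}=\log(1+\partial_1F_k^{\xi^*})-\log(1+\partial_1F_k^{\xi_0})$ and $|\partial_1F_k|\leq C\lambda^{-\alpha}$. The functions $F_k^{\xi^*}$ and $F_k^\xi$ agree off a set of expected volume $o(1)$. Hence
\begin{equation}\label{generator}
u_{t_k}=\partial_1F_k^{\xi}+v_k+v_k',\qquad\text{with $v_k$ independent of $\xi$ and }\ \E\|v_k'\|_2^2=o(\lambda^{-2\alpha}).
\end{equation}

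Let $\omega_{k,I}$ equal $\omega_I$ if $I$ lies in a coarse cube of color $k$, and $0$ otherwise. For fixed $k$, these variables are orthogonal and have norm at most $1$. Define the \emph{responses}
$$U_{k,s}^I=\frac{m\,2^{j\alpha}}{a\,p_I}\ \E(\omega_{k,I}\,u_s),$$
and assemble those of generation $j$ into a map $U^j_{k,s}:\T\to\ell^2(\cI_j)$. Similarly, put $\Psi^j=(\psi_I)_{I\in\cI_j}$. Bessel's inequality, applied at each point to \eqref{relator}, gives
\begin{equation}\label{relator2}
\Big\|\sum_{i=1}^q U^j_{k,s_i}\circ\rho(s_{i-1}\cdots s_1)\Big\|_\infty=o(1).
\end{equation}
If $I\neq I'$, then at least one of $\omega_I$ and $\omega_{I'}$ is independent of the other two factors in $\omega_I\sigma_{I'}\omega_{I'}$. It follows that $\E(\omega_{k,I}\,\partial_1F_{k'})=\delta_{kk'}\,a\,2^{-j\alpha}p_I\psi_I/m$. So \eqref{generator} and Bessel's inequality give
\begin{equation}\label{generator2}
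\big\|U^j_{k,t_{k'}}-\delta_{kk'}\Psi^j\big\|_2=o(1).
\end{equation}

\subsection{The size of a response}

Let $h=\sum_{l\geq0}\Delta_lh$ be a smooth Littlewood--Paley decomposition on $\T$. Thus $\Delta_lh$ has frequencies of size at most $2^{l+1}$, and at least $2^{l-1}$ if $l>0$. Put $\Delta_l=0$ for $l<0$, and define
$$[h]_l=2^{ln/m}\|\Delta_lh\|_m .$$
Bernstein's inequality says that $[h]_l\leq C\,2^{ln/p}\|\Delta_lh\|_p$ for $2\leq p\leq m$.

\begin{lemma}\label{size lem}
Let $p=m$ in case (I), $p=2$ in case (II), and $p\in\{2,m\}$ in case (III). For each $j$, let $P_j$ be an orthogonal projection of $\ell^2(\cI_j)$, and let $h^I_{k,s}$ be the $I$-th coordinate of $P_jU^j_{k,s}$. Then
$$\Av\,[h^I_{k,s}]_{j+d}\leq C\,2^{d(n/p-\alpha)}\qquad\text{for all } d\in\Z,$$
with $C$ independent of $d$ and of the projections.
\end{lemma}

\begin{proof}
We drop the subscripts $k$ and $s$. Projections do not increase $\ell^2$ norms, and the $\ell^p$ norm is at most the $\ell^2$ norm. Therefore
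$$\Av\,[h^I]_{j+d}^p\leq\frac{C}{V}\sum_j2^{-jn}\,2^{(j+d)n}\sum_{I\in\cI_j}\|\Delta_{j+d}h^I\|_p^p\leq\frac{C\,2^{dn}}{V}\sum_j\|\Delta_{j+d}U^j\|_p^p .$$
It suffices to bound the last sum by $CV2^{-dp\alpha}$.

In case (I), we have $\|\Delta_lu\|_\infty\leq C2^{-l\alpha}$ for every outcome. Bessel's inequality gives $\|\Delta_{j+d}U^j\|_\infty\leq C2^{-d\alpha}$, and there are $J=V/|Q|$ terms in the sum.

In cases (II) and (III), $\alpha$ is an integer and the weak derivatives of $u$ of order at most $\alpha$ are bounded. Define $g_j\geq 0$ by
$$g_j^2=\sum_{|\gamma|\leq\alpha}\ \sum_{I\in\cI_j}\big(\E(\omega_{k,I}\,\partial^\gamma u)\big)^2 .$$
Bessel's inequality, now applied to all generations together, gives $\sum_jg_j^2\leq C$ almost everywhere. Hence $\sum_j\|g_j\|_p^p\leq C$. The operator $2^{l\alpha}\Delta_l$ is a sum over $|\gamma|\leq\alpha$ of $\partial^\gamma$ followed by convolution with a kernel of uniformly bounded $L^1$ norm. By Minkowski's inequality, $\|\Delta_{j+d}U^j\|_p\leq Ca^{-1}2^{-d\alpha}\|g_j\|_p$. So the sum is at most $Ca^{-p}2^{-dp\alpha}$, and in both cases $a^{-p}\leq CV$.
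\end{proof}

We can now choose a single cube and a single point.

\begin{proposition}\label{approx prop}
There are constants $K,c>0$ with the following property. For each large $J$, one can choose $w$, a bounded action $\rho$, a pair $(I,x)$, continuous functions $h_{k,s}$ on $\T$, and a function $\tilde b=\sum_{I'\in\cI_j}b_{I'}\psi_{I'}$, so that the following hold as $J\to\infty$.
\begin{enumerate}[(i)]
\item $[h_{k,s}]_l\leq K\,2^{-c|l-j|}$ for all $l$.
\item For each relator $s_q\cdots s_1$, the sum $\sum_i h_{k,s_i}\circ\rho(s_{i-1}\cdots s_1)$ tends to $0$ uniformly.
\item $2^{jn}\|h_{k,t_{k'}}-\delta_{kk'}\tilde b\|_2^2\to0$.
\item The point $x$ lies in the middle third of $I$, and $\sum_{I'}(b_{I'}-\delta_{II'})^2\leq(4\|\psi\|_\infty)^{-2}$.
\item For each $g\in\Pi$, the sequence $2^j|\rho(g)x-x|$ has no accumulation point in $(0,\infty)$.
\item $2^j\sup_Q|\rho(t_k)-\id|\to0$.
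\item $h_{k,s}=0$ if $s=t^\nu_{k'}$ with $\nu\geq2$. Within $[-L,L]^n$, the function $h_{k,s}$ vanishes on $\{x_1>-1/L\}$ if $s\in A$, and on $\{x_1<1/L\}$ if $s\in B$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first choose the projections. In case (III), let $P_j$ be the identity. In cases (I) and (II), fix a large integer $d_0$. Take the subspace of $\ell^2(\cI_j)$ spanned by the real and imaginary parts of the Fourier coefficients of all the $U^j_{k,s}$ at frequencies of size at most $2^{j-d_0}$, and let $P_j$ project onto its orthogonal complement. For large $w$, the kernel of $P_j$ has dimension at most $C2^{(j-d_0)n}$.

Given $(I,x)$, put $h_{k,s}=h^I_{k,s}$, and let $(b_{I'})$ be the $I$-th row of $P_j$. We show that some pair has the required properties.

The average of $\sum_{I'}(b_{I'}-\delta_{II'})^2$ is $V^{-1}\sum_j2^{-jn}\dim\ker P_j\leq C2^{-d_0n}$. So we can fix $d_0$, independently of $J$, such that (iv) holds on a set of measure at least $3^{-n}/2$.

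In each case, Lemma \ref{size lem} allows a value of $p$ with $n/p<\alpha$, so $\Av[h_{k,s}]_{j+d}$ decays exponentially as $d\to+\infty$. It also decays exponentially as $d\to-\infty$. Indeed, in cases (I) and (II) it vanishes for $d<-d_0$, and in case (III) we may take $p=2$, for which $n/p>\alpha$. Thus for some $c>0$ we have
$$\Av\sum_{k,s}\sum_d2^{c|d|}[h_{k,s}]_{j+d}\leq C.$$
For a large $K$ independent of $J$, property (i) therefore fails on a set of measure at most $3^{-n}/8$.

By \eqref{generator2}, the quantity in (iii), summed over $k$ and $k'$, has average $o(1)$. For large $w$ it is at most $1/J$ off a set of measure $3^{-n}/8$. By Lemma \ref{resonance lem}, the resonant pairs also have measure at most $3^{-n}/8$ once $J$ is large. Choose a pair that satisfies (iv) and avoids these three sets. This gives (i), (iii), (iv) and (v).

The quantities in (ii) and (vi) are $o(1)$ uniformly over all pairs, by \eqref{relator2} and the bound $|F_k|\leq C\lambda^{-r}$. So we may also take $w$ large enough that they are at most $1/J$. Finally, the vanishing in (vii) holds for every $u_s$, and hence for linear combinations of them.
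\end{proof}

\section{Completing the proof}

We now pass to the limit. The next lemma explains the role of condition (i).

\begin{lemma}\label{sampling lem}
Let $h_J$ be continuous functions on $\T$ with $[h_J]_l\leq K2^{-c|l-j_J|}$ for all $l$. Then the rescaled functions $h_J(2^{-j_J}\,\cdot\,)$ are uniformly bounded and uniformly equicontinuous. Moreover, if $y^1_J,\dots,y^q_J$ are points whose pairwise distances, multiplied by $2^{j_J}$, tend to infinity, then
$$\limsup_{J\to\infty}\Big(\sum_{i=1}^q|h_J(y^i_J)|^m\Big)^{1/m}\leq C,$$
with $C$ independent of $q$.
\end{lemma}

\begin{proof}
There is a Schwartz function $\chi$ such that convolution with $2^{ln}\chi(2^l\,\cdot\,)$ fixes $\Delta_lh$. H\"older's inequality gives
$$|\Delta_lh(y)|^m\leq C\,2^{ln}\int_{\R^n}|\chi(2^l(y-y'))|\,|\Delta_lh(y')|^m\,dy' .$$
Summing, we get $\sum_{y\in Y}|\Delta_lh(y)|^m\leq C[h]_l^m$ for every $2^{-l}$-separated set $Y\subset\T$. In particular $\|\Delta_lh\|_\infty\leq C[h]_l$, and so $\|D\Delta_lh\|_\infty\leq C2^l[h]_l$. These two bounds prove the first assertion.

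For the second, consider the $\ell^m$ norm of $\Delta_{j_J+d}h_J$ on the given points. It is always at most $Cq2^{-c|d|}$. For fixed $d$ and large $J$, the points are $2^{-j_J-d}$-separated, and the norm is at most $C2^{-c|d|}$. Now sum over $d$, using the first bound to dominate the series.
\end{proof}

\begin{proof}[Proof of Proposition \ref{locus prop}]
Suppose some locus has an interior point, and take the sequences given by Proposition \ref{approx prop}. We suppress the index $J$. Pass to a subsequence along which, for all $g$, $k$ and $s$, the points $\rho(g)x$ and the numbers $h_{k,s}(\rho(g)x)$ converge. By (v), we may also assume that each sequence $2^j|\rho(g)x-x|$ tends to $0$ or to $\infty$.

For fixed $g$, the maps $\rho(g)$ are uniformly bi-Lipschitz. It follows that the elements for which this limit is $0$ form a subgroup $\Pi_0$. It also follows that $2^j|\rho(g)x-\rho(g')x|$ tends to $0$ if $g\Pi_0=g'\Pi_0$, and to $\infty$ otherwise. Let $\Omega=\Pi/\Pi_0$, with base point $y_0$, and define
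$$\beta_k(s)(gy_0)=\lim h_{k,s}(\rho(g)x),\qquad s\in S.$$
By (i) and Lemma \ref{sampling lem}, this is well defined and $\beta_k(s)\in\ell^m(\Omega)$. By (ii), $\beta_k$ extends to a cocycle on $\Pi$. We check the conditions of Lemma \ref{obstruction lem}.

The $\psi_{I'}$, $I'\in\cI_j$, have disjoint supports, so by (iv) the functions $\tilde b(2^{-j}\,\cdot\,)$ are uniformly Lipschitz. Hence the differences in (iii), rescaled in the same way, are uniformly equicontinuous. They tend to $0$ in $L^2$, and therefore uniformly. This shows that $\beta_k(t_{k'})=\delta_{kk'}b$, where $b(gy_0)=\lim\tilde b(\rho(g)x)$.

We have $\psi_I(x)=1$, and for large $J$ no cube of generation $j$ contains the representatives of two given distinct points of $\Omega$. So (iv) gives $\|b-\delta_{y_0}\|_2\leq1/4$, and
$$\sum_yb(y)^m\geq(3/4)^m-(1/4)^m>0.$$
If $b(gy_0)\neq0$, then $\rho(g)x\in Q$ for large $J$, and (vi) shows that each $t_k$ fixes $gy_0$. This proves (a).

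Condition (b) follows from (vii). For (c), let $\Omega_-$ consist of the points $gy_0$ for which $\lim\rho(g)x$ has first coordinate at most $0$, and let $\Omega_+$ be its complement. The required properties follow from (vii) and the conditions on the supports of $\rho(A)$ and $\rho(B)$. We have contradicted Lemma \ref{obstruction lem}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{group thm}]
By Lemma \ref{locus lem} and Proposition \ref{locus prop}, for each $N$ the tuples $(f^1,\dots,f^N)$ whose classes are linearly dependent modulo $D_m$ form a meager subset of $X^N$. Mycielski's theorem \cite[Theorem 19.1]{Kechris} says that, given a meager subset of each finite power of a perfect Polish space, there is a Cantor set whose tuples of distinct points avoid all of these subsets. The classes $z(f)$, for $f$ in such a Cantor set, are independent modulo $D_m$.
\end{proof}

\subsection{Homotopy groups}

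Let $\overline{BG}$ be the classifying space for compactly supported foliated $\R^n$-products of class $C^r$, and put $Y=\Omega^n\BG^r_n$. A foliated product over a complex $W$ is a framed Haefliger structure on $W\times\R^n$ that is standard near infinity, so it gives a map $W\to Y$. The Mather--Thurston theorem says that the resulting map $\overline{BG}\to Y$ is a homology isomorphism \cite{Th74, Ma79}; see also \cite{Ts85, Ts89}. Composing its inverse with holonomy, we get a map
$$\Phi:H_m(Y)\cong H_m(\overline{BG})\to H_m(G)/D_m .$$

For $f\in X$, the isotopies $\id+\tau_kf_k$, $0\leq\tau_k\leq1$, commute with one another. They define a foliated product over the $m$-torus whose holonomy class is $z(f)$. By Theorem \ref{group thm}, the image of $\Phi$ has dimension at least $2^{\aleph_0}$.

On the other hand, $\Phi$ vanishes on Pontryagin products of classes of positive degree. To see this, represent the two classes by foliated products over finite complexes $W_-$ and $W_+$. After translating, we may assume that they are supported in $\{x_1<0\}$ and $\{x_1>0\}$ respectively. Together they define a foliated product over $W_-\times W_+$. Its map to $Y$ is the loop product in the first coordinate, and the holonomy of the product class lies in $D_m$.

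Since $Y$ is a connected loop space, its rational homology is generated as an algebra by the image of the Hurewicz map \cite{MM}. Therefore $\pi_m(Y)\otimes\Q=\pi_{n+m}(\BG^r_n)\otimes\Q$ surjects onto the image of $\Phi$. This proves Theorem \ref{main thm}, of which both statements in Corollary \ref{cor} are special cases. \qed

\end{document}
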